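\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rt}{\rho^{1/2}}
\allowdisplaybreaks

\begin{document}

\title[Infinite volume dynamics for quantum gases]{Infinite volume dynamics for interacting quantum gases in the continuum at every temperature and chemical potential}
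\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the time evolution of an infinite Bose or Fermi gas in $\R^d$ in thermal equilibrium, for smooth superstable pair potentials of decay rate $|x|^{-\alpha}$, $\alpha>2d$. There is no smallness assumption and no ultraviolet cutoff. Whenever the finite volume Gibbs states converge, all time-dependent correlation functions converge as well. The limiting evolution acts by automorphisms of the von Neumann algebra of the limit state, and this state satisfies the KMS condition. As in the work of Bourgain and Bulut on the radial NLS, the convergence comes from a priori bounds which the invariance of the Gibbs state provides at all times.

We also prove a propagation bound which is uniform in the volume. For rapidly decaying potentials it gives an almost linear light cone.
\end{abstract}
\maketitle

\section{Introduction}

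This paper constructs the time evolution, in infinite volume and in thermal equilibrium, for the quantized nonlinear Schr\"odinger equation
\begin{equation}\label{equation}
i\partial_t\psi(x)=(-\Delta+U(x))\psi(x)+\int_{\R^d}V(x-y)\psi^*(y)\psi(y)\,dy\;\psi(x),
\end{equation}
where $d\geq1$ and $\psi$ is a Bose or Fermi field. The real external potential $U$ includes the chemical potential, and is bounded together with all of its derivatives. The pair potential $V$ is real and even. We assume that for some $\alpha>2d$ and all multi-indices $\mathsf a$,
\begin{equation}\label{decay}
|\partial^{\mathsf a}V(x)|\leq C_{\mathsf a}\langle x\rangle^{-\alpha}.
\end{equation}
We also assume that $V$ is superstable in the sense of Ruelle \cite{R1}: there are $c_0,c_1>0$ such that every finite configuration $(x_i)$ satisfies
\begin{equation}\label{superstable}
\sum_{i\neq j}V(x_i-x_j)\geq\sum_{z\in\Z^d}(c_0n_z^2-c_1n_z),
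\end{equation}
with $n_z$ the number of points in $z+[0,1)^d$. For instance, \eqref{superstable} holds if $V\geq0$ and $V(0)>0$. It persists when a positive definite function is added to $V$, so attractive wells are allowed.

To formulate the problem, we begin in finite volume. For a bounded open set $\Lambda$, let $\cF(\Lambda)$ be the symmetric or antisymmetric Fock space over $L^2(\Lambda)$. The Hamiltonian of \eqref{equation} acts on the $N$-particle sector as
\[
H=\sum_{i=1}^N\big(-\Delta_i+U(x_i)\big)+\sum_{i<j}V(x_i-x_j),
\]
with Dirichlet boundary conditions. At inverse temperature $\beta>0$ the Gibbs state has density matrix $\rho=e^{-\beta H}/\tr e^{-\beta H}$, and it is invariant:
\begin{equation}\label{invariance}
e^{itH}\rho\,e^{-itH}=\rho.
\end{equation}

Observables are described by local algebras. For a test function $f$, set $a(f)=\int\bar f\psi$ and consider the unitary operators
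\[
G_f=e^{a^*(f)-a(f)}\ \ \text{(bosons)},\qquad G_f=a(f)+a^*(f),\ \ \|f\|_{L^2}=1\ \ \text{(fermions)}.
\]
For $X$ bounded and open, $\fA(X)$ is the von Neumann algebra generated by the $G_f$ with $f\in C_c^\infty(X)$. It is isomorphic to the algebra of all bounded operators on $\cF(X)$, and it acts on $\cF(\Lambda)$ whenever $\Lambda\supset X$. We put $\fA=\bigcup_X\fA(X)$.

Now take bounded open sets $\Lambda_n$ and potentials $U_n$ whose derivatives of each order are bounded uniformly in $n$. We require that every ball is contained in $\Lambda_n$, with $U_n=U$ on it, once $n$ is large. Thus boundary fields are permitted. Let $H_n$ and $\rho_n$ be the corresponding Hamiltonians and density matrices, and write
\[
\omega_n(A)=\tr(\rho_nA),\qquad \tau^n_t(A)=e^{itH_n}Ae^{-itH_n}.
\]
Suppose that $\omega_n\to\omega$ on $\fA$. Do the Green's functions $\omega_n(\tau^n_{t_1}(A_1)\cdots\tau^n_{t_k}(A_k))$ converge? If so, do they define an evolution of the observables of the state $\omega$ itself?

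For classical particles, the equilibrium dynamics was constructed by Lanford \cite{La} and by Marchioro, Pellegrinotti and Presutti \cite{MPP}. The classical NLS on the line was treated by Bourgain \cite{B} and by Bringmann and Staffilani \cite{BS}. For quantum spin systems the interactions are bounded, and the evolutions converge in norm \cite{LR,BR}. In a continuous quantum gas, both the velocities and the local densities are unbounded.

Ruelle \cite{R2} proved convergence of the Green's functions for dilute gases. Outside that regime, the standard construction (\cite[\S6.3]{BR}, \cite{P2}) selects a subsequence by compactness. It produces a unitary group on a Hilbert space which may be larger than the GNS space of $\omega$. It does not show that $\omega$ determines the Green's functions, or that the evolution preserves the von Neumann algebra of $\omega$. Dubin and Sewell \cite{DS} derived such an evolution from postulated convergence properties.

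Dynamics on the CAR algebra are known for fermions whose interaction has an ultraviolet regularization \cite{NT,GNRS,HLS}. For unregularized pair potentials, Buchholz \cite{Bu} and Siebert \cite{Si} obtained automorphisms of enlarged algebras, defined through the sectors of finite particle number. The closest result to ours is that of Deuchert, Lampart and Lemm \cite{DLL}. They construct the dynamics and KMS states for \emph{lattice} bosons, where the kinetic energy is controlled by the particle number. To the best of our knowledge, the two questions above have remained open in the continuum.

\subsection{Main results}

We write $B_R$ for the open ball of radius $R$ about the origin. Our first theorem answers both questions.

\begin{theorem}\label{thm1}
Assume \eqref{decay} and \eqref{superstable}, and let $\beta>0$. For either statistics, $(\omega_n)$ has a subsequence which converges on $\fA$. Consider any such subsequence, still denoted $(\omega_n)$, with limit $\omega$. Let $(\mathcal H,\pi,\Omega)$ be the GNS representation of $\omega$ and let $\fM=\pi(\fA)''$.

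Then $\omega$ is locally normal. There is a strongly continuous unitary group $W_t$ on $\mathcal H$, fixing $\Omega$, such that $\tau_t=W_t(\cdot)W_t^*$ maps $\fM$ onto $\fM$ and has the following properties.
\begin{itemize}
\item[(a)] For all $A_1,\dots,A_k\in\fA$ and $t_1,\dots,t_k\in\R$,
\[
\lim_{n\to\infty}\omega_n\big(\tau^n_{t_1}(A_1)\cdots\tau^n_{t_k}(A_k)\big)=\big\langle\Omega,\tau_{t_1}(\pi(A_1))\cdots\tau_{t_k}(\pi(A_k))\Omega\big\rangle.
\]
\item[(b)] The vector $\Omega$ defines a $(\tau,\beta)$-KMS state on $\fM$.
\item[(c)] There are bounded self-adjoint operators $H^R\in\fA(B_R)$, independent of $\beta$ and $\omega$, such that for every $A\in\fA$
\[
\pi\big(e^{itH^R}Ae^{-itH^R}\big)\longrightarrow\tau_t(\pi(A))\quad\text{as }R\to\infty,
\]
strongly and locally uniformly in $t$.
\end{itemize}
\end{theorem}

No further subsequence is taken in (a), and nothing is assumed about phase transitions or condensation. By (b), the physical evolution is the modular group of $\omega$, up to a rescaling of time.

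The proof adapts the idea of Bourgain and Bulut \cite{BB}. They use invariance of the Gibbs measure to obtain space-time bounds on solutions, with a threshold that grows slowly with the truncation parameter. These bounds are then inserted into a difference estimate whose small error absorbs the growth. Our version has three ingredients:
\begin{itemize}
\item[(i)] moment bounds of all orders for the local particle number and the local energy in the Gibbs state, uniformly in the volume (Propositions \ref{prop-number} and \ref{prop-reg});
\item[(ii)] a comparison of the true evolution with one in which each local energy is cut off spectrally at a small power of $R$ (Proposition \ref{prop-comp}). We measure the difference $X$ by $\|\rt X\rt\|_1$. By \eqref{invariance} this norm is conserved, so the bounds in (i) are available at every time in Duhamel's formula;
\item[(iii)] an energy estimate for locally perturbed states, which upgrades this weak comparison to strong convergence (Lemma \ref{lem-right}).
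\end{itemize}

Several devices have precedents. For lattice bosons, Kuwahara and Saito \cite{KS} truncate occupation numbers before applying a Lieb--Robinson bound, and Yin and Lucas \cite{YL} weight operators by $\rt$ on both sides. Splitting a power law interaction at an intermediate range appears in \cite{FGCG}. The estimates in (i) rest on a form of the energy-entropy balance inequality \cite[Theorem 5.3.15]{BR}. Bounds on local particle numbers for Bose gases were obtained earlier by Park \cite{P1} using Wiener integrals; we do not use them.

Our second theorem describes how far an observable spreads.

\begin{theorem}\label{thm2}
Assume \eqref{decay} and \eqref{superstable}, and let $\beta,\delta>0$. For every $R\geq1$, $t\in\R$ and $A\in\fA(B_{R/2})$ there is $A_t\in\fA(B_R)$ with $\|A_t\|\leq\|A\|$ and
\[
\big\|\rho_n^{1/2}\big(\tau_t^n(A)-A_t\big)\rho_n^{1/2}\big\|_1\leq C\,\langle t\rangle^{\alpha-d+1}R^{2d-\alpha+\delta}\,\|A\|
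\]
for all $n$ such that $B_{R+3\sqrt d}\subset\Lambda_n$ and $U_n=U$ on this ball. The constant is independent of $n$, $R$, $t$ and $A$.
\end{theorem}

If $V$ is a Schwartz function, $\alpha$ may be taken arbitrarily large. The error is then $O(R^{-k})$ for every $k$ in any region $|t|\leq R^{1-\epsilon}$, $\epsilon>0$.

\subsection*{Outline of the paper}
Section 2 fixes notation and writes the Hamiltonian as a sum of local energies. Section 3 contains the equilibrium estimates, and Section 4 the comparison with the truncated evolution. Theorem \ref{thm1} is proved in Section 5 and Theorem \ref{thm2} in Section 6.

\section{Preliminaries}

\subsection{Notation}
In Sections 2--4 we fix one pair $(\Lambda_n,U_n)$ and drop the index. We write $\E[A]=\tr(\rho A)$. Constants may depend on $d$, $\beta$, $V$, the bounds on $U$ and the exponents involved, but never on $\Lambda$. As usual $\langle x\rangle=(1+|x|^2)^{1/2}$. The trace norm is $\|\cdot\|_1$, and $\fS$ is the Hilbert space of Hilbert--Schmidt operators on $\cF(\Lambda)$, with norm $\|\cdot\|_2$.

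A symmetric function of the particle positions is identified with a multiplication operator. Thus $N_X$ is the number of particles in $X$. For $z\in\Z^d$ we set
\[
Q_z(r)=z+(-r,r)^d,\quad Q_z=Q_z(1),\quad N_z=N_{Q_z},\quad m_z=1+\sum_i\langle x_i-z\rangle^{-\alpha}.
\]
The second quantization of a one-particle operator $k$ is $d\Gamma(k)=\sum_ik_i$. For both statistics, an element of $\fA(X)$ which preserves the particle number commutes with $\fA(Y)$ if $X\cap Y=\emptyset$.

On each sector, $H$ is a bounded perturbation of the Dirichlet Laplacian, with domain $\bigcap_iD(\Delta_i)$. By \eqref{superstable}, $H\geq d\Gamma(-\Delta)+c_\Lambda N^2-CN$ for some $c_\Lambda>0$. Hence $e^{-\beta H}$ is trace class, and for fixed $\Lambda$ all moments of $H$, $N$ and $d\Gamma(-\Delta)$ are finite. We fix an orthonormal basis of eigenvectors $\Psi$ of $H$, with definite particle numbers and eigenvalues $E_\Psi$.

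\begin{lemma}\label{lem-create}
Let $g\geq0$ be a function of the configuration which increases by at most a factor $L$ when a particle is added. If $f\in L^2(X)$ and $\Xi$ is an $N$-particle vector, then
\[
\|g\,a^*(f)\Xi\|^2\leq L^2\|f\|_{L^2}^2\,\langle\Xi,g^2(1+N_X)\Xi\rangle.
\]
\end{lemma}

\begin{proof}
We have $a^*(f)\Xi=(N+1)^{-1/2}\sum_{i=1}^{N+1}\pm f(x_i)\Xi(\hat x_i)$, where $\hat x_i$ is the configuration with $x_i$ removed. Only particles in $X$ contribute to the sum. By Cauchy--Schwarz,
\[
g^2|a^*(f)\Xi|^2\leq\frac{L^2}{N+1}\sum_i|f(x_i)|^2\,\big(g^2(1+N_X)|\Xi|^2\big)(\hat x_i).
\]
Integration gives the claim.
\end{proof}

\subsection{The Liouvillian}
Let $\cL$ be the self-adjoint operator on $\fS$ defined by $e^{it\cL}X=e^{itH}Xe^{-itH}$. It multiplies the matrix element $\langle\Psi,X\Psi'\rangle$ by $E_\Psi-E_{\Psi'}$. Comparing matrix elements, we find
\begin{equation}\label{kms}
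\|e^{-\beta\cL/2}(A\rt)\|_2=\|A^*\rt\|_2
\end{equation}
for bounded $A$, and also for the products of field operators and multiplication operators used below. In particular, the negative spectrum of $\cL$ carries exponentially little of $A\rt$.

Let $\Phi(x)=\sum_jV(x-x_j)$. For an $N$-particle vector, $\psi(x)\Xi=\sqrt N\,\Xi(x,\cdot)$. If $\Xi\in D(H)$, separating the first particle from the others gives
\[
\psi(x)H\Xi=\big(-\Delta_x+U(x)+\Phi(x)+H\big)\psi(x)\Xi.
\]
Let $g$ be a smooth real function of the configuration which, with its first two derivatives, is bounded by a polynomial in $N$. We apply the last identity to the columns of $g\rt$, and use $H\rt=\rt H$. The $\fS$-valued function $v(x)=\psi(x)g\rt$ then belongs to $H_0^1(\Lambda;\fS)$ and satisfies
\begin{equation}\label{field}
\big(-\Delta+U+\Phi+\cL\big)v=\psi(x)[H,g]\rt.
\end{equation}
Here $\Phi(x)$ acts by left multiplication. Every term lies in $L^2(\Lambda;\fS)$, by the finiteness of moments noted above.

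\subsection{Description of the local energies}
Choose a real $\theta\in C_c^\infty(Q_0)$ whose translates $\theta_z=\theta(\cdot-z)$ satisfy $\sum_z\theta_z^2=1$. Let $k_z\geq0$ be the self-adjoint operator on $L^2(\Lambda)$ associated with the closed form $\|\nabla(\theta_zf)\|_{L^2}^2$, on the domain $\{f:\theta_zf\in H_0^1(\Lambda)\}$. It commutes with $\mathbf 1_{Q_z}$ and vanishes on functions supported outside $Q_z$. On the domain of the Dirichlet Laplacian we have $k_z=\theta_z(-\Delta)\theta_z$ and
\[
-\Delta=\sum_zk_z-\sum_z|\nabla\theta_z|^2.
\]

For $z,z'\in\Z^d$, define
\begin{align*}
h_z&=d\Gamma(k_z),\\
h_{zz'}&=\frac12\sum_{i\neq j}\theta_z(x_i)^2\theta_{z'}(x_j)^2V(x_i-x_j)+\delta_{zz'}\sum_i\big(\theta_z^2U-|\nabla\theta_z|^2\big)(x_i).
\end{align*}
We let $\gamma$ range over both kinds of indices, and attach to it a set $S_\gamma$ and a weight $w_\gamma$:
\[
S_z=Q_z,\quad w_z=1,\qquad S_{zz'}=Q_z\cup Q_{z'},\quad w_{zz'}=\langle z-z'\rangle^{-\alpha}.
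\]
Only finitely many $h_\gamma$ are nonzero on $\cF(\Lambda)$. Each eigenvector $\Psi$ lies in the domain of all of them, and
\begin{equation}\label{decomp}
H\Psi=\sum_\gamma h_\gamma\Psi.
\end{equation}
The spectral projections of $h_\gamma$ preserve the particle number and belong to $\fA(S_\gamma\cap\Lambda)$. When $S_\gamma\subset\Lambda$, they do not depend on $\Lambda$. Finally,
\begin{equation}\label{weights}
\sum_{\gamma:\,S_\gamma\cap Q_z\neq\emptyset}w_\gamma\leq C\qquad\text{for every }z.
\end{equation}

\section{Equilibrium estimates}

In this section we bound all moments of the local energies in the Gibbs state. We first need a weighted form of superstability. Fix $D$ with $d<D<\alpha-d$. For $z_0\in\Z^d$ and $0<\epsilon\leq1$, put
\[
\kappa(x)=\langle\epsilon(x-z_0)\rangle^{-D},\qquad M=1+\sum_i\kappa(x_i),\qquad I_z=\sum_{i\neq j}\theta_z(x_i)^2V(x_i-x_j).
\]

\begin{lemma}\label{lem-stab}
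There are $\epsilon,c,C>0$, independent of $z_0$, such that every configuration satisfies
\[
\sum_z\kappa(z)I_z\geq cM^2-CM.
\]
\end{lemma}

\begin{proof}
Let $z_i\in\Z^d$ be such that $x_i\in z_i+[0,1)^d$. Apply \eqref{superstable} to the particles with $\kappa(z_i)>s$, and integrate over $0<s<1$. This gives
\begin{equation}\label{levels}
\sum_{i\neq j}\min\{\kappa(z_i),\kappa(z_j)\}\,V(x_i-x_j)\geq\sum_z\kappa(z)(c_0n_z^2-c_1n_z).
\end{equation}
Since $|\nabla\log\kappa|\leq D\epsilon$, we have
\[
\Big|\sum_z\kappa(z)\theta_z(x_i)^2-\min\{\kappa(z_i),\kappa(z_j)\}\Big|\leq C\kappa(z_i)\min\{1,\epsilon\langle z_i-z_j\rangle\}.
\]
We use $n_zn_{z'}\leq n_z^2+n_{z'}^2$ and $\kappa(z)\leq C\langle z-z'\rangle^D\kappa(z')$. The difference between $\sum_z\kappa(z)I_z$ and the left side of \eqref{levels} is then at most
\[
C\Big(\sum_{y\in\Z^d}\min\{1,\epsilon\langle y\rangle\}\langle y\rangle^{D-\alpha}\Big)\sum_z\kappa(z)n_z^2,
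\]
with $C$ independent of $\epsilon$. Because $D-\alpha<-d$, the sum over $y$ tends to zero with $\epsilon$. Fix $\epsilon$ so that the whole error is at most $\frac{c_0}2\sum_z\kappa(z)n_z^2$.

It remains to note that $M-1$ is comparable to $\sum_z\kappa(z)n_z$. As $\sum_z\kappa(z)<\infty$, Cauchy--Schwarz gives $(M-1)^2\leq C\sum_z\kappa(z)n_z^2$.
\end{proof}

The next estimate holds up to the boundary of $\Lambda$.

\begin{proposition}\label{prop-number}
For every $p\geq1$ and $z_0\in\Z^d$ we have $\E[m_{z_0}^p]\leq C_p$.
\end{proposition}

\begin{proof}
Take $\epsilon$ from Lemma \ref{lem-stab}. Since $m_{z_0}\leq M$, it is enough to bound the moments of $M$. Let $g=M^k$ with $k\geq1$ an integer, and let $v(x)=\psi(x)g\rt$.

Fix $z$ with $Q_z\cap\Lambda\neq\emptyset$. Let $(e_j)$ be a real orthonormal basis of Dirichlet eigenfunctions of $Q_z\cap\Lambda$, with eigenvalues $\lambda_j$. Domain monotonicity gives $\sum_je^{-\beta\lambda_j/2}\leq C$. Set
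\[
v_j=\int e_j\theta_zv\,dx=a(\theta_ze_j)\,g\rt.
\]
For all real $y$ one has $-y\leq\frac12\lambda_j+\beta^{-1}e^{-\beta\lambda_j/2}e^{-\beta y}$. We apply this with $y=\cL$, and then use \eqref{kms} and Lemma \ref{lem-create} with $L=2^k$. The result is
\[
\langle v_j,-\cL v_j\rangle\leq\tfrac12\lambda_j\|v_j\|_2^2+Ce^{-\beta\lambda_j/2}\,\E[g^2(1+N_z)].
\]
Since $\theta_zv\in H_0^1(Q_z\cap\Lambda;\fS)$, summing over $j$ yields
\begin{equation}\label{eeb}
\int\theta_z^2\langle v,-\cL v\rangle\,dx\leq\frac12\int\|\nabla(\theta_zv)\|_2^2\,dx+C\,\E[g^2(1+N_z)].
\end{equation}

On the other hand, let $\nu_z=\sum_i\theta_z(x_i)^2$. By \eqref{field} and an integration by parts, the left side of \eqref{eeb} equals
\begin{equation}\label{lhs}
\int\Big(\|\nabla(\theta_zv)\|_2^2+(\theta_z^2U-|\nabla\theta_z|^2)\|v\|_2^2\Big)dx+\E[g^2I_z]-\re\E\big[g\nu_z[H,g]\big].
\end{equation}
The integral of $(\theta_z^2U-|\nabla\theta_z|^2)\|v\|_2^2$ is $O(\E[g^2N_z])$.

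For the last term, let $\nabla$ and $\Delta$ act on all particle coordinates. Then $[H,g]=-\Delta g-2\nabla g\cdot\nabla$, and so
\[
\re\langle\Psi,g\nu_z[H,g]\Psi\rangle=\int\nabla(g\nu_z)\cdot\nabla g\;|\Psi|^2.
\]
We have $|\nabla_ig|\leq CM^{k-1}\kappa(x_i)$, whence $|\nabla g|\leq Cg$. Also $\nu_z+\sum_i|\nabla_i\nu_z|\leq CN_z$. The last term of \eqref{lhs} is therefore $O(\E[g^2N_z])$ as well.

Comparing \eqref{eeb} with \eqref{lhs}, we obtain
\[
\E[g^2I_z]\leq C\,\E[g^2(1+N_z)].
\]
This is trivially true for the remaining $z$. Multiply by $\kappa(z)$ and sum over $z$. Since $\sum_z\kappa(z)(1+N_z)\leq CM$, Lemma \ref{lem-stab} and H\"older's inequality give
\[
\E[M^{2k+2}]\leq C\,\E[M^{2k+1}]\leq C\,\E[M^{2k+2}]^{\frac{2k+1}{2k+2}}.
\]
The left side is finite, so it is bounded by a constant.
\end{proof}

We turn to the kinetic energy. In view of \eqref{kms}, the operator $-\Delta+\cL$ in \eqref{field} behaves as if it were elliptic.

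\begin{proposition}\label{prop-reg}
Let $u(x)=\psi(x)\rt$, and suppose that $Q_z(2)\subset\Lambda$. Then for all integers $s\geq0$ and all $r<2$,
\[
\|u\|_{H^s(Q_z(r);\fS)}\leq C_{s,r}.
\]
\end{proposition}

\begin{proof}
Removing a particle decreases $m_z$. Proposition \ref{prop-number} therefore gives, for every $p\geq0$,
\begin{equation}\label{weightedL2}
\int_{Q_z(2)}\|m_z^p\,u(x)\|_2^2\,dx\leq\E\big[m_z^{2p}N_{Q_z(2)}\big]\leq C_p.
\end{equation}
This contains the case $s=0$.

Assume the claim for some $s$ and all $r<2$. Given $r$, choose $r'\in(r,2)$ and a real $\zeta\in C_c^\infty(Q_z(r'))$ equal to one on $Q_z(r)$. By \eqref{field} with $g=1$, the function $w=\zeta u$ solves
\[
(-\Delta+\cL)w=F,\qquad F=[-\Delta,\zeta]u-(U+\Phi)w.
\]

We claim that $\|F\|_{H^{s-1}}\leq C$. For the commutator, which is a first order operator, this is the induction hypothesis. For $x\in Q_z(2)$, assumption \eqref{decay} gives $|\partial_x^{\mathsf a}(U+\Phi)(x)|\leq C_{\mathsf a}m_z$. If $s=0$, the second term of $F$ is thus bounded in $L^2$ by \eqref{weightedL2}. If $s\geq1$, we use the Leibniz rule and the inequality $m\langle\xi\rangle^{s-1}\leq\langle\xi\rangle^s+m^s$ to get
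\[
\|(U+\Phi)w\|_{H^{s-1}}\leq C\|m_zw\|_{H^{s-1}}\leq C\big(\|w\|_{H^s}+\|m_z^sw\|_{L^2}\big)\leq C.
\]
The claim follows.

Taking the Fourier transform in $x$, we have
\[
(|\xi|^2+\cL)\hat w(\xi)=\hat F(\xi),\qquad\hat w(\xi)=a(\zeta e^{i\xi\cdot x})\rt.
\]
Let $|\xi|\geq1$, and let $\Pi$ be the spectral projection of $\cL$ onto $[-|\xi|^2/2,\infty)$. The equation gives $\|\Pi\hat w(\xi)\|_2\leq2|\xi|^{-2}\|\hat F(\xi)\|_2$. By \eqref{kms} and Lemma \ref{lem-create},
\[
\|(1-\Pi)\hat w(\xi)\|_2\leq e^{-\beta|\xi|^2/4}\,\|a^*(\zeta e^{i\xi\cdot x})\rt\|_2\leq Ce^{-\beta|\xi|^2/4}.
\]
Hence $\|w\|_{H^{s+1}}\leq C(1+\|w\|_{L^2}+\|F\|_{H^{s-1}})\leq C$, which completes the induction.
\end{proof}

For $K\geq1$ we define the truncated local energies by the spectral theorem:
\[
h_\gamma^K=h_\gamma\,\mathbf 1_{\{|h_\gamma|\leq Kw_\gamma\}}.
\]

\begin{corollary}\label{cor-tail}
Let $\gamma$ be any pair $zz'$, or a site $z$ with $Q_z(2)\subset\Lambda$. Then for all $p\geq1$ and $K\geq1$,
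\[
\|h_\gamma\rt\|_2\leq Cw_\gamma,\qquad\|(h_\gamma-h_\gamma^K)\rt\|_2\leq C_pK^{-p}w_\gamma.
\]
\end{corollary}

\begin{proof}
By Chebyshev's inequality, it suffices to prove $\E[|h_\gamma|^p]\leq C_pw_\gamma^p$ for all integers $p\geq2$. For pairs this follows from $|h_{zz'}|\leq Cw_{zz'}m_zm_{z'}$ and Proposition \ref{prop-number}.

For a site, the operators $k_{z,i}$ and $\mathbf 1_{Q_z}(x_i)$, $1\leq i\leq N$, form a commuting family on $L^2(\Lambda^N)$. Moreover $k_{z,i}$ vanishes where $x_i\notin Q_z$. Their joint functional calculus gives
\[
h_z^p\leq N_z^{p-1}\sum_ik_{z,i}^p\leq d\Gamma(k_z^{2p})+N_z^{2p-1}.
\]
Finally, $k_z$ acts on $u$ as a second order differential operator with smooth coefficients supported in $Q_z$. Therefore
\[
\E[d\Gamma(k_z^{2p})]=\int\|k_z^pu\|_2^2\,dx\leq C\|u\|_{H^{2p}(Q_z(3/2);\fS)}^2,
\]
and Propositions \ref{prop-number} and \ref{prop-reg} apply.
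\end{proof}

\section{Commutator estimate for the truncated evolution}

Let $R,K\geq1$ and $\ell\geq4\sqrt d$. Call $\gamma$ \emph{short} if $\diam S_\gamma\leq\ell$, and \emph{long} otherwise. Let $\cG$ be the set of short $\gamma$ with $S_\gamma\subset B_R$, and define
\begin{equation}\label{truncated}
H^{R,K,\ell}=\sum_{\gamma\in\cG}h_\gamma^K\in\fA(B_R),\qquad\sigma_t(A)=e^{itH^{R,K,\ell}}Ae^{-itH^{R,K,\ell}}.
\end{equation}
Throughout this section we assume $B_{R+3\sqrt d}\subset\Lambda$. The operator \eqref{truncated} is bounded, and it depends on neither $\Lambda$ nor $\beta$. The argument of Lieb and Robinson \cite{LR} applies to it, and we include the proof.

\begin{lemma}\label{lem-LR}
There is a constant $C_0\geq4$ with the following property. Suppose that $C_0K\ell\langle t\rangle\leq R$. Let $A\in\fA(B_{R/2})$, and let $B\in\fA(Y)$ preserve the particle number, where $\dist(Y,B_{R/2})\geq R/4$. Then
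\[
\|[\sigma_t(A),B]\|\leq CR^de^{-R/(4\ell)}\|A\|\,\|B\|.
\]
\end{lemma}

\begin{proof}
We may take $t\geq0$. Let $c(X,t)$ be the supremum of $\|[\sigma_t(A'),B]\|$ over the unit ball of $\fA(X)$. Then $c(X,0)=0$ if $X\cap Y=\emptyset$, and always $c(X,t)\leq2\|B\|$.

Let $H_X$ be the sum of the terms of \eqref{truncated} with $S_\gamma\cap X\neq\emptyset$. For $A'\in\fA(X)$, the commutator $f(t)=[\sigma_t(A'),B]$ satisfies
\[
f'=i[\sigma_t(H_X),f]-i\big[\sigma_t(A'),[\sigma_t(H_X),B]\big].
\]
The first term generates a unitary conjugation. Consequently
\[
c(X,t)\leq c(X,0)+2K\sum_{\gamma\in\cG:\,S_\gamma\cap X\neq\emptyset}w_\gamma\int_0^tc(S_\gamma,s)\,ds.
\]

We iterate this inequality, starting from $X=B_{R/2}$. Only chains of successively overlapping sets $S_\gamma$ which reach $Y$ contribute, and these have at least $R/(4\ell)$ links. By \eqref{weights},
\[
c(B_{R/2},t)\leq CR^d\|B\|\sum_{j\geq R/(4\ell)}\frac{(C_1Kt)^j}{j!}.
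\]
If $C_0\geq4e^2C_1$, the $j$th term is at most $e^{-j}$, and the lemma follows.
\end{proof}

The following proposition is where the invariance \eqref{invariance} enters the difference estimate.

\begin{proposition}\label{prop-comp}
Suppose that $C_0K\ell\langle t\rangle\leq R$. Then for all $A\in\fA(B_{R/2})$ and $p\geq1$,
\begin{multline*}
\big\|\rt\big(e^{itH}Ae^{-itH}-\sigma_t(A)\big)\rt\big\|_1\\
\leq C_p|t|\,R^d\big(K^{-p}+\ell^{d-\alpha}+KR^de^{-R/(4\ell)}\big)\|A\|.
\end{multline*}
\end{proposition}

\begin{proof}
Let $h$ be self-adjoint with $h\rt\in\fS$, and let $B$ be bounded. We write
\[
[h,B]_\rho=(h\rt)^*B\rt-\rt B\,(h\rt).
\]
The Cauchy--Schwarz inequality for traces gives
\begin{equation}\label{two-sided}
\|[h,B]_\rho\|_1\leq2\|B\|\,\|h\rt\|_2.
\end{equation}
If $h$ is bounded, then $[h,B]_\rho=\rt[h,B]\rt$, whose trace norm is at most $\|[h,B]\|$.

Put $B(s)=\sigma_s(A)\in\fA(B_R)$, and consider
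\[
Z(s)=e^{i(t-s)H}\rt B(s)\rt e^{-i(t-s)H}.
\]
Since $H\rt\in\fS$, this function is $C^1$ in trace norm. Since $H$ commutes with $\rho$, the quantity to be estimated is $\|Z(0)-Z(t)\|_1$, and
\[
\|Z'(s)\|_1=\big\|[H,B(s)]_\rho-[H^{R,K,\ell},B(s)]_\rho\big\|_1.
\]

Let $\Psi,\Psi'$ be eigenvectors, and abbreviate $B=B(s)$. By \eqref{decomp},
\[
\langle H\Psi,B\Psi'\rangle-\langle B^*\Psi,H\Psi'\rangle=\sum_\gamma\big(\langle h_\gamma\Psi,B\Psi'\rangle-\langle B^*\Psi,h_\gamma\Psi'\rangle\big).
\]
If $S_\gamma\cap B_R=\emptyset$, then $B$ commutes with the spectral projections of $h_\gamma$, and the corresponding term vanishes.

Corollary \ref{cor-tail} applies to all the remaining indices, because $B_{R+3\sqrt d}\subset\Lambda$. We divide them into $\cG$, the set $\cG'$ of short indices not in $\cG$, and the set $\cG''$ of long indices. Then
\begin{align*}
&[H,B]_\rho-[H^{R,K,\ell},B]_\rho\\
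&\qquad=\sum_{\gamma\in\cG\cup\cG'}[h_\gamma-h_\gamma^K,B]_\rho+\sum_{\gamma\in\cG''}[h_\gamma,B]_\rho+\sum_{\gamma\in\cG'}[h_\gamma^K,B]_\rho\\
&\qquad=:\mathrm{(I)}+\mathrm{(II)}+\mathrm{(III)}.
\end{align*}

By \eqref{two-sided}, Corollary \ref{cor-tail} and \eqref{weights},
\[
\|\mathrm{(I)}\|_1\leq C_pR^dK^{-p}\|A\|.
\]
Every long index is a pair with $|z-z'|>\ell/2$. In the same way we obtain
\[
\|\mathrm{(II)}\|_1\leq C\|A\|\sum_{\gamma\in\cG''}w_\gamma\leq CR^d\ell^{d-\alpha}\|A\|.
\]
For $\gamma\in\cG'$, the set $S_\gamma$ lies outside $B_{R-\ell}$, and $\ell\leq R/4$. Lemma \ref{lem-LR} therefore gives
\[
\|\mathrm{(III)}\|_1\leq CR^de^{-R/(4\ell)}\|A\|\sum_{\gamma\in\cG'}Kw_\gamma\leq CKR^{2d}e^{-R/(4\ell)}\|A\|.
\]
Integrating in $s$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1}: convergence of the truncated evolutions}

We restore the index $n$, and begin with the states. Let $X$ be a cube, let $\Delta_X$ be its Neumann Laplacian, and let $\rho_{n,X}$ be the density matrix on $\cF(X)$ of the restriction of $\omega_n$ to $\fA(X)$. For large $n$, Proposition \ref{prop-reg} gives
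\[
\tr\big(\rho_{n,X}\,d\Gamma(1-\Delta_X)\big)=\|\psi(\cdot)\rho_n^{1/2}\|_{H^1(X;\fS)}^2\leq C_X.
\]
The operator $d\Gamma(1-\Delta_X)$ has compact resolvent, so the $\rho_{n,X}$ are precompact in trace norm. A diagonal argument yields a subsequence which converges on $\fA$. The same compactness shows that every limit $\omega$ is normal on each $\fA(X)$. From now on we assume that $\omega_n\to\omega$ on $\fA$.

Proposition \ref{prop-comp} does not directly control $\|X\rho_n^{1/2}\|_2$. To pass to this norm, we show that local operators can be moved across $\rho_n^{1/2}$, uniformly in $n$.

\begin{lemma}\label{lem-right}
Let $B\in\fA$ and $\eta>0$. There is a constant $C_{B,\eta}$ such that, for all large $n$, some operator $B_n'$ on $\cF(\Lambda_n)$ satisfies
\[
\|B_n'\|\leq C_{B,\eta},\qquad\|B\rho_n^{1/2}-\rho_n^{1/2}B_n'\|_2\leq\eta.
\]
\end{lemma}

\begin{proof}
We omit the index $n$. Let $\mathcal P$ be the set of $B\in\fA$ which have this property for every $\eta$. It is a linear space. It is also an algebra, since
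\[
B_1B_2\rt-\rt B_1'B_2'=B_1(B_2\rt-\rt B_2')+(B_1\rt-\rt B_1')B_2',
\]
and we may choose $B_2'$ first and $B_1'$ afterwards.

For $B\in\fA$ we have $\|B\rho_n^{1/2}\|_2^2\to\omega(B^*B)$. Hence $\mathcal P$ is closed for the seminorm $\omega(B^*B)^{1/2}$. By local normality and von Neumann's density theorem, the $*$-algebra generated by the $G_f$ is dense in $\fA$ for this seminorm. The adjoint of $G_f$ is again a generator. It thus suffices to treat $B=G_f$.

Put $X=B\rt$. We first show that
\begin{equation}\label{energy}
\langle X,\cL X\rangle=\tr(X^*HX)-\tr(\rho H)\leq C_f.
\end{equation}
In terms of the field,
\begin{align*}
\tr(X^*HX)&=\int\big(\|\nabla\psi(x)X\|_2^2+U(x)\|\psi(x)X\|_2^2\big)\,dx\\
&\qquad+\frac12\iint V(x-y)\|\psi(y)\psi(x)X\|_2^2\,dx\,dy,
\end{align*}
and the same formula holds with $\rt$ in place of $X$.

For bosons $\psi(x)B=B\psi(x)+f(x)B$, and for fermions $\psi(x)B=-B\psi(x)+f(x)$. In both cases $\psi(x)X=\pm Bu(x)+f(x)Y$, where $\|Y\|_2=1$ and $Y$ is independent of $x$. Since $B$ is unitary, the one-body terms for $X$ and $\rt$ differ by $O_f(1)$, by Proposition \ref{prop-reg}.

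Next, let $u_2(x,y)=\psi(y)\psi(x)\rt$. Applying the commutation relation twice gives
\[
\|\psi(y)\psi(x)X-Bu_2(x,y)\|_2\leq b(x,y),
\]
where
\[
b(x,y)=|f(x)|\,\|u(y)\|_2+|f(y)|\,\|u(x)\|_2+|f(x)f(y)|.
\]
The two-body terms therefore differ by at most $\iint|V(x-y)|\,(2b\|u_2\|_2+b^2)$. On a product of two unit cubes, $b$ and $u_2$ are bounded in $L^2$, by Proposition \ref{prop-number}. Moreover $b$ vanishes there unless one of the cubes meets $\supp f$. Summing with the help of \eqref{decay} proves \eqref{energy}.

Now $|y|\leq y+2\beta^{-1}e^{-\beta y}$ for all real $y$. By \eqref{energy} and \eqref{kms}, it follows that $\langle X,|\cL|X\rangle\leq C_f+2/\beta$. Since $(1-e^{-y^2/2})^2\leq|y|$, we obtain for $r>0$
\[
\|X-e^{-r^2\cL^2/2}X\|_2^2\leq r(C_f+2/\beta).
\]
Choose $r$ so that this is at most $\eta^2$, and set
\[
B'=\frac1{\sqrt{2\pi}\,r}\int_\R e^{-(s+i\beta/2)^2/(2r^2)}\,e^{isH}Be^{-isH}\,ds.
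\]
Then $\|B'\|\leq e^{\beta^2/(8r^2)}$. With $y=E_\Psi-E_{\Psi'}$, we have
\[
\langle\Psi,B'\Psi'\rangle=e^{\beta y/2-r^2y^2/2}\langle\Psi,B\Psi'\rangle.
\]
Hence $\rt B'=e^{-r^2\cL^2/2}X$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\delta>0$ with $2\delta(\alpha-d)<\alpha-2d$. For large $R$, let $H^R$ and $\sigma_t^R$ be given by \eqref{truncated}, with the potential $U$ and with
\[
K=R^\delta,\qquad\ell=R^{1-2\delta}.
\]
Fix $A\in\fA$ and $T>0$, and write $X=X_{n,R,t}=\tau_t^n(A)-\sigma_t^R(A)$. For large $R$, the hypothesis of Proposition \ref{prop-comp} holds for all $|t|\leq T$. We have $R^d\ell^{d-\alpha}\to0$ by the choice of $\delta$. Taking $p>d/\delta$, we obtain
\begin{equation}\label{weak}
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{|t|\leq T}\|\rho_n^{1/2}X\rho_n^{1/2}\|_1=0.
\end{equation}

We claim that, for every $B\in\fA$,
\begin{equation}\label{strong}
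\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{|t|\leq T}\|XB\rho_n^{1/2}\|_2=0.
\end{equation}
Every element of $\fA$ is a linear combination of four unitaries in $\fA$, so we may assume that $A$ is unitary. Then $\tau_t^n(A)\rho_n^{1/2}$ and $\sigma_t^R(A)\rho_n^{1/2}$ are unit vectors of $\fS$, and
\[
\|X\rho_n^{1/2}\|_2^2=2\re\big\langle\tau_t^n(A)\rho_n^{1/2},X\rho_n^{1/2}\big\rangle.
\]
Apply Lemma \ref{lem-right} to $A$. By \eqref{invariance}, $\tau_t^n(A)\rho_n^{1/2}$ is within $\eta$ of $\rho_n^{1/2}\tau_t^n(A_n')$ for every $t$. Hence
\[
\|X\rho_n^{1/2}\|_2^2\leq2C_{A,\eta}\|\rho_n^{1/2}X\rho_n^{1/2}\|_1+4\eta.
\]
Together with \eqref{weak}, this proves \eqref{strong} for $B=1$. For general $B$, the same lemma gives $\|XB\rho_n^{1/2}\|_2\leq C_{B,\eta}\|X\rho_n^{1/2}\|_2+2\eta$, and \eqref{strong} follows.

For $R,R'$ fixed, the operator $(\sigma_t^R(A)-\sigma_t^{R'}(A))B$ is local. Therefore
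\[
\big\|\pi\big(\sigma_t^R(A)-\sigma_t^{R'}(A)\big)\pi(B)\Omega\big\|=\lim_{n\to\infty}\big\|(X_{n,R',t}-X_{n,R,t})B\rho_n^{1/2}\big\|_2.
\]
By \eqref{strong}, the bounded family $\pi(\sigma_t^R(A))$ converges strongly, locally uniformly in $t$. Call its limit $\hat\tau_t(A)\in\fM$. Since this applies to both $A$ and $A^*$, the map $\hat\tau_t:\fA\to\fM$ is a $*$-homomorphism.

We now consider the Green's functions. Given $A_1,\dots,A_k$, $t_1,\dots,t_k$ and $\eta>0$, we claim that some $B\in\fA$ satisfies both
\begin{align*}
\limsup_{n\to\infty}\big\|\big(\tau^n_{t_1}(A_1)\cdots\tau^n_{t_k}(A_k)-B\big)\rho_n^{1/2}\big\|_2&\leq\eta,\\
\big\|\big(\hat\tau_{t_1}(A_1)\cdots\hat\tau_{t_k}(A_k)-\pi(B)\big)\Omega\big\|&\leq\eta.
\end{align*}
The claim is trivial for the empty product. Suppose that $B_0$ works for the last $k-1$ factors, with error $\eta/(2+2\|A_1\|)$. By \eqref{strong}, $B=\sigma^R_{t_1}(A_1)B_0$ then works for all $k$ factors when $R$ is large. Since $\omega_n(B)\to\omega(B)$, we conclude that
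\begin{equation}\label{green}
\omega_n\big(\tau^n_{t_1}(A_1)\cdots\tau^n_{t_k}(A_k)\big)\longrightarrow\big\langle\Omega,\hat\tau_{t_1}(A_1)\cdots\hat\tau_{t_k}(A_k)\Omega\big\rangle.
\end{equation}

Next we construct the unitary group. By \eqref{green} and \eqref{invariance}, $\|\hat\tau_t(A)\Omega\|^2=\omega(A^*A)$. Thus
\[
W_t\pi(A)\Omega=\hat\tau_t(A)\Omega
\]
defines an isometry of $\mathcal H$, with $W_0=1$ and $W_t\Omega=\Omega$. The right side is a locally uniform limit of continuous functions of $t$, so $W_t$ is strongly continuous. Using \eqref{green} and \eqref{invariance} once more, we find
\begin{align*}
\big\|W_s\pi(\sigma_t^R(A))\Omega-W_{s+t}\pi(A)\Omega\big\|
&=\lim_{n\to\infty}\big\|\tau_s^n\big(\sigma_t^R(A)-\tau_t^n(A)\big)\rho_n^{1/2}\big\|_2\\
&=\lim_{n\to\infty}\|X_{n,R,t}\,\rho_n^{1/2}\|_2.
\end{align*}
Letting $R\to\infty$ gives $W_sW_t=W_{s+t}$. Hence $(W_t)$ is a unitary group.

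As $\hat\tau_t$ is multiplicative, $W_t\pi(A)=\hat\tau_t(A)W_t$. This means that $\tau_t(\pi(A))=\hat\tau_t(A)\in\fM$. It follows that $\tau_t(\fM)\subset\fM$ for all $t$, and equality holds by the group property. We have now proved (a) and (c).

For (b), we use the following criterion \cite[Proposition 5.3.12]{BR}. A normal state $\varphi$ is $(\tau,\beta)$-KMS if and only if
\begin{equation}\label{kms-int}
\int_\R F(t)\,\varphi(A\tau_t(B))\,dt=\int_\R F(t+i\beta)\,\varphi(\tau_t(B)A)\,dt
\end{equation}
for all $A,B$ in the algebra and all $F$ with Fourier transform in $C_c^\infty(\R)$.

The identity \eqref{kms-int} holds for each pair $(\omega_n,\tau^n)$. By \eqref{green} and dominated convergence, it holds for $\varphi=\langle\Omega,\cdot\,\Omega\rangle$ and $A,B\in\pi(\fA)$. By Kaplansky's theorem, each element of $\fM$ is a strong$^*$ limit of a bounded net in $\pi(\fA)$. Along such nets, $\varphi(A\tau_t(B))=\langle A^*\Omega,W_tB\Omega\rangle$ and $\varphi(\tau_t(B)A)=\langle W_tB^*\Omega,A\Omega\rangle$ converge uniformly in $t$. Thus \eqref{kms-int} holds on $\fM$.
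\end{proof}

\begin{remark}
It follows from (b) that $\Omega$ is separating for $\fM$, and that $t\mapsto\tau_{-\beta t}$ is its modular group \cite[Corollary 5.3.9 and Theorem 5.3.10]{BR}. In particular, the limiting Green's functions depend on the sets $\Lambda_n$ and the boundary fields only through the static state $\omega$.
\end{remark}

\section{The propagation bound}

To prove the second theorem, we let the range $\ell$ depend on time.

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $\delta$ is small. Put
\[
\delta_1=\frac{\delta}{2(\alpha-d)},\qquad K=R^{\delta_1},\qquad\ell=\frac{R^{1-2\delta_1}}{\langle t\rangle}.
\]
Suppose first that $R^{\delta_1}<C_0$ or that $\ell<4\sqrt d$. In either case $\langle t\rangle^{\alpha-d+1}R^{2d-\alpha+\delta}$ is bounded below by a positive constant, and we take $A_t=A$.

Otherwise $C_0K\ell\langle t\rangle\leq R$, and we take $A_t=\sigma_t(A)$ as in \eqref{truncated}. In Proposition \ref{prop-comp}, choose $p\geq(\alpha-d)/\delta_1$. Since $R/\ell\geq R^{2\delta_1}$, both $K^{-p}$ and $KR^de^{-R/(4\ell)}$ are $O(R^{d-\alpha})$. The remaining term satisfies
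\[
|t|\,R^d\ell^{d-\alpha}\leq\langle t\rangle^{\alpha-d+1}R^{2d-\alpha+\delta},
\]
which gives the stated bound.
\end{proof}

\begin{remark}
The smoothness of $V$ is used only in Proposition \ref{prop-reg}, and Theorem \ref{thm1} needs only finitely many derivatives, depending on $d$ and $\alpha$. Our argument does not cover hard cores or Coulomb singularities, for which high moments of the local kinetic energy should be infinite. It also leaves open the range $\alpha\leq2d$ and the case $\beta=\infty$.
\end{remark}

\begin{remark}
In part (a) of Theorem \ref{thm1}, each Gibbs state evolves under its own Hamiltonian, with no truncation. In part (c), the state is already the infinite volume one, and the approximating Hamiltonians are truncated. We have not shown that the untruncated evolutions $\pi(\tau_t^n(A))$ converge in the representation of $\omega$. These evolutions do not preserve $\omega$, so invariance gives no a priori bounds for them.
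\end{remark}

\end{document}
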